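\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Av{{\mathbb E}_L}
\def\h{{\mathfrak h}}
\def\cD{{\mathcal D}}
\def\E{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cX{{\mathcal X}}
\def\d{{\rm d}}
\def\dg{{\rm d}}
\def\od{{\rm od}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\ran{\operatorname{ran}}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Binding conditions in the Bogoliubov--Dirac--Fock model]
{Binding conditions for atoms and molecules in the
Bogoliubov--Dirac--Fock model of QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
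We prove that two oppositely charged clusters always bind in the
Hartree--Fock approximation of no-photon QED, with the Dirac sea and the
exchange term included. As a consequence, every neutral atom or molecule has
a ground state, for every nuclear charge, every coupling constant
$0<\alpha<4/\pi$, and every ultraviolet cutoff not below the electron mass.
\end{abstract}

\maketitle

\section{Introduction}

In Schr\"odinger's theory, a nucleus of charge $Z$ binds $N$ electrons
whenever $N<Z+1$. This theorem of Zhislin \cite{Zh}, preceded by Kato's result
on Helium \cite{Ka}, is proved in two steps. One first shows that a ground
state can fail to exist only if the system can break into clusters at no cost
in energy. It therefore suffices to verify the binding conditions
\begin{equation}\label{binding}
 E^\nu(N)<E^\nu(N-K)+E^0(K),\qquad K\neq0,
\end{equation}
where $E^\nu(N)$ is the lowest energy of $N$ electrons in the field of a
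nuclear charge density $\nu$. One then places the clusters at a large distance
$L$ from each other. Their Coulomb attraction is of order $L^{-1}$, and it
exceeds the errors made in joining them.

A relativistic theory must also account for the Dirac sea. The
Bogoliubov--Dirac--Fock (BDF) model of Chaix and Iracane \cite{CI} does so at
the Hartree--Fock level, neglecting transverse photons. It describes the
electrons together with the polarized vacuum, and it allows for the creation
of pairs. Its mathematical foundations were laid in \cite{BBHS,HLS1,HLSo} for
coupling constants $\alpha<4/\pi$. The number $N$ is now the number of
electrons minus the number of positrons, so that $K$ in \eqref{binding} takes
both signs.

The first step of the above program was carried out for the BDF model by
Hainzl, Lewin and S\'er\'e \cite{HLS2}. They showed that \eqref{binding} is
equivalent to the compactness of all minimizing sequences. They also verified
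\eqref{binding} in two limiting regimes, namely weak coupling and the
non-relativistic limit. To our knowledge, it has remained open whether the
binding conditions hold, and whether even a neutral atom exists, for general
values of the parameters.

The difficulty is that each cluster is surrounded by a cloud of virtual pairs
which extends to infinity. The overlap of two such clouds changes their
kinetic and exchange energies. These changes are of order $L^{-1}$ by scaling,
so they compete with the Coulomb attraction.

Barbaroux, Chen and Vugalter \cite{BCV} met an obstacle of this kind in
non-relativistic QED, where the cloud consists of photons (see also
\cite{GLL,LL}). Their idea is to use the equation satisfied by the ground
state of a cluster. It gives enough infrared regularity of the cloud to turn
the error $O(L^{-1})$ suggested by scaling into $o(L^{-1})$, and then the
Coulomb term decides.

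In the present paper we carry this idea over to the Dirac sea. The cloud of a
charged cluster does contain a part that contributes at order $L^{-1}$. We
show that this part is universal: it is the net charge of the cluster times a
function that depends only on the free vacuum. The rest of the cloud is
regular enough to contribute $o(L^{-1})$. We do not cut the clouds off, but
superpose them and average over their relative position. The universal parts
then divide the Coulomb interaction by a finite dielectric constant, and leave
its sign unchanged.

This proves \eqref{binding} whenever the two clusters have net charges of
opposite signs. Every splitting of a neutral system is of this type, so
neutral atoms and molecules always exist, even for supercritical nuclei. For a
positive ion we prove that no electron can escape. The emission of positrons,
which is expected to occur in very strong fields, is excluded here only under
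an additional explicit condition.

Let us compare this with the closest earlier results. Gravejat, Lewin and
S\'er\'e \cite{GLS} proved the existence of atoms and the renormalization of
charge for all $\alpha$ in the \emph{reduced} BDF model. There the exchange
term is dropped and the energy is convex. For the full model, Sok proved the
existence of a free electron \cite{So1}, and studied atoms and charge
renormalization \cite{So2}, when $\alpha$ and $\alpha\log\Lambda$ are small;
here $\Lambda$ is the ultraviolet cutoff. We need neither convexity nor a
small parameter. From \cite{So1} we take the observation that an electron
lowers its energy by polarizing the vacuum, as a polaron does (compare
\cite{LR}). The separation of the linear response from the self-consistent
equation follows \cite{GLS,CL}.

\section{Definitions and main results}\label{s2}

We use units in which $\hbar$, $c$ and the bare electron mass equal one.
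Throughout the paper,
$$
 0<\alpha<4/\pi,\qquad 1\le\Lambda<\infty .
$$
The one-particle space is $\h=L^2(B_\Lambda,\C^4)$, where $B_\Lambda$ is the
ball $|p|\le\Lambda$ in momentum space. We identify it by Fourier
transformation with a space of functions of $x\in\R^3$.

The free vacuum is described by a matrix function $\cD(p)$ that solves
\begin{equation}\label{free}
 \cD(p)=\boldsymbol\alpha\cdot p+\beta+\frac{\alpha}{4\pi^2}
 \int_{B_\Lambda}\frac{S(p')}{|p-p'|^2}\,\d p',\qquad S={\rm sgn}\,\cD ,
\end{equation}
where $\boldsymbol\alpha,\beta$ are the Dirac matrices. It was constructed in
\cite{LS,HLSo}, and by \cite{HLSo} it has the form
\begin{equation}\label{free2}
 \cD(p)=g_1(|p|)\,\boldsymbol\alpha\cdot\frac{p}{|p|}+g_0(|p|)\,\beta,
 \qquad g_0\ge1,\quad g_1(|p|)\ge|p| .
\end{equation}
Thus $\omega(p)=|\cD(p)|\ge\sqrt{1+|p|^2}$ is a scalar. We set
$$
 m=\inf\omega\ge1,\qquad \Pi_\pm=\tfrac12(1\pm S).
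$$

For an operator $Q$ on $\h$, we write $Q^{+-}=\Pi_+Q\Pi_-$ and so on, and
$$
 Q^{\dg}=Q^{++}+Q^{--},\qquad Q^{\od}=Q^{+-}+Q^{-+}.
$$
The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Let
$\cX$ be the Banach space of self-adjoint $Q$ with
$\|Q^{\dg}\|_1+\|Q^{\od}\|_2<\infty$. The set of states is
$$
 \cQ=\{Q\in\cX:\ 0\le\Pi_-+Q\le1\},
$$
and the charge of a state is $q(Q)=\Tr Q^{\dg}$. A state is \emph{pure} if
$P=\Pi_-+Q$ is a projection. The charge of a pure state is an integer
\cite{ASS,HLS1}.

If an operator $Y$ has the kernel $Y(p,p')$, its \emph{fibre} at momentum
transfer $k$ is
$$
 Y[k](p)=Y(p+k,p),\qquad p\in\Omega_k=B_\Lambda\cap(B_\Lambda-k).
$$
We regard it as an element of $L^2(\Omega_k,\C^{4\times4})$, so that
$\|Y\|_2^2=\int\|Y[k]\|^2\d k$. With the convention
$\hat f(k)=\int e^{-ikx}f(x)\d x$ for densities, the density of $Q$ is given by
$\hat\rho_Q(k)=\int\tr Q[k](p)\,\d p$. The direct and exchange forms are
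$$
 D(f,g)=\int\frac{\overline{\hat f(k)}\,\hat g(k)}{2\pi^2|k|^2}\,\d k,\qquad
 X(Q,Q')=\iint\frac{\tr Q(x,y)^*Q'(x,y)}{|x-y|}\,\d x\,\d y .
$$

The nuclei are described by a real function $\nu\in L^1(\R^3)$ with
$D(\nu,\nu)<\infty$, and $Z=\int\nu$. The BDF energy is
\begin{equation}\label{energy}
 \E^\nu(Q)=\Tr(\cD Q^{\dg})+\frac\alpha2D(\rho_Q-\nu,\rho_Q-\nu)
 -\frac\alpha2X(Q,Q).
\end{equation}
This is the functional of \cite{HLS2} plus the constant
$\frac\alpha2D(\nu,\nu)$. For $s\in\R$, let
$$
 E^\nu(s)=\inf\{\E^\nu(Q):\ Q\in\cQ,\ q(Q)=s\}.
$$
A minimizer will be called a ground state. Ground states of integer charge are
pure (Lemma~\ref{lem:lieb}).

Our main result is the following.

\begin{theorem}\label{main}
Let $M,K\in\Z$ satisfy $(M-Z)K<0$. Then
\begin{equation}\label{strict}
 E^\nu(M+K)<E^\nu(M)+E^0(K).
\end{equation}
\end{theorem}

In particular, if $N<Z+1$, then \eqref{binding} holds for all $K\ge1$. The
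consequences for the existence of ground states are as follows.

\begin{theorem}\label{main2}
Let $N\in\Z$.
\begin{itemize}
\item[i)] If $|N-Z|<1$, then \eqref{binding} holds for all
$K\in\Z\setminus\{0\}$, and $E^\nu(N)$ has a ground state. In particular,
every neutral atom or molecule has a ground state.
\item[ii)] The energies $E^0(1)$ and $E^0(-1)$ of a free electron and a free
positron have ground states.
\item[iii)] If $N\le Z-1$, then $E^\nu(N)$ has a ground state provided that
\begin{equation}\label{positron}
 E^\nu(N)<E^\nu(N+j)+E^0(-j)\quad\text{for all integers }1\le j\le Z-N .
\end{equation}
This condition holds if $\alpha\le2/\pi$ and
$\alpha D(\nu,\nu)<(8-3\pi\alpha)N$.
\end{itemize}
\end{theorem}

\begin{remark}
Parts i) and ii) require no upper bound on $\alpha Z$ or on
$\alpha\log\Lambda$. The assumption $\Lambda\ge1$ serves only to ensure that
$\omega$ attains its minimum in the interior of $B_\Lambda$.
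\end{remark}

The proof also determines the charge of a ground state as seen from far away.

\begin{theorem}\label{main3}
There is a constant $\varepsilon_0\in(1,\infty)$, depending only on $\alpha$
and $\Lambda$, such that every ground state $Q$ for $E^\nu(N)$, $N\in\Z$,
satisfies
$$
 \lim_{L\to\infty}\int(\rho_Q-\nu)(x)\,e^{-|x|^2/4L^2}\d x
 =\frac{N-Z}{\varepsilon_0}.
$$
\end{theorem}

Below, positive constants $c,C$ may depend on $\alpha$, $\Lambda$, $\nu$ and on
the ground states under consideration, but not on the length $L$ or on
translation parameters.

\section{Self-energy of an electron}\label{s3}

In this section we show that a dressed electron has energy strictly less than
$m$. We first collect some facts about the functional \eqref{energy}.

\subsection{The energy in momentum space}
Let $\cK$ denote convolution with $(2\pi^2|p|^2)^{-1}$. It is bounded on
$L^2(B_\Lambda)$, and
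$$
 X(Q,Q')=\int\langle Q[k],\cK Q'[k]\rangle\,\d k .
$$
The fibres of off-diagonal operators lie in the subspace
$\cO_k\subset L^2(\Omega_k,\C^{4\times4})$ that is the range of the orthogonal
projection
$$
 f(p)\mapsto\Pi_+(p+k)f(p)\Pi_-(p)+\Pi_-(p+k)f(p)\Pi_+(p).
$$
The image of the constant unit matrix is
$$
 e_k(p)=\big(\Pi_-(p+k)-\Pi_-(p)\big)S(p).
$$
By Lemma~\ref{lem:vac} in the Appendix,
\begin{equation}\label{ek}
 \|e_k\|+\|e_k\|_{L^4}\le C|k|,\qquad
 \|e_k\|\ge c|k|\quad\text{for small }|k| .
\end{equation}
We have $\hat\rho_{Q^{\od}}(k)=\langle e_k,Q^{\od}[k]\rangle$ and
$|\hat\rho_{Q^{\dg}}(k)|\le\|Q^{\dg}\|_1$. It follows that $\E^\nu$ is a
continuous quadratic polynomial on $\cX$.

To $Q\in\cX$ we associate the functions
$$
 r=\hat\rho_Q-\hat\nu,\qquad
 v(k)=\frac{r(k)}{2\pi^2|k|^2}\,\chi(|k|\le2\Lambda),
$$
and the self-adjoint operators $V$ and $R$ with kernels
$$
 V(p,p')=v(p-p'),\qquad
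 R(p,p')=\int\frac{Q(p-l,p'-l)}{2\pi^2|l|^2}\,\d l .
$$
Since $|k|v\in L^2$, the operator $V$ is bounded. The operators $R$ and
$V^{\od}$ are Hilbert--Schmidt, with fibres $\cK Q[k]$ and $v(k)e_k$. The
mean-field operator is
$$
 H=\cD+W,\qquad W=\alpha(V-R).
$$
For self-adjoint $Y$ of trace class,
\begin{equation}\label{expand}
 \E^\nu(Q+Y)=\E^\nu(Q)+\Tr(HY)
 +\frac\alpha2\big(D(\rho_Y,\rho_Y)-X(Y,Y)\big).
\end{equation}
The last term vanishes if $Y$ has rank one.

For $Q\in\cQ$, the inequality $P^2\le P$ reads
\begin{equation}\label{T}
 Q^2\le T:=Q^{++}-Q^{--},
\end{equation}
with equality for pure states. Kato's inequality $\cK\le\frac\pi2|p|$ gives
$X(Q,Q)\le\frac\pi2\Tr(\omega Q^2)$. Hence, as in \cite{BBHS},
\begin{equation}\label{coercive}
 \E^\nu(Q)\ge\kappa\Tr(\omega T)\ge\kappa m|q(Q)|,\qquad
 \kappa=1-\frac{\pi\alpha}4>0 .
\end{equation}
In particular, minimizing sequences are bounded in $\cX$.

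\subsection{The gain from polarizing the vacuum}

\begin{theorem}\label{thm:self}
We have $\mu:=\max\{E^0(1),E^0(-1)\}<m$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:vac}, there is an interior point $p_0$ of $B_\Lambda$ with
$\omega(p)=m+o(|p-p_0|)$. Let $u(p)\in\ran\Pi_\pm(p)$ be a unit vector depending
continuously on $p$ near $p_0$. Let $0\le f\in C_0^\infty(\R^3)$ be normalized
in $L^2$. For large $L$, we set
$$
 \varphi(p)=L^{3/2}f\big(L(p-p_0)\big)u(p),\qquad \gamma=\pm\pr\varphi .
$$
Then $\gamma$ is a pure state of charge $\pm1$, and
$$
 \E^0(\gamma)=\langle\varphi,\omega\varphi\rangle=m+o(L^{-1}).
$$

Let $V,R,W$ be associated with $\gamma$ and $\nu=0$. The direct and exchange
terms cancel on $\varphi$, so $W\varphi=0$. Since $|\hat\rho_\gamma(k)|\ge1/2$
for $|k|\le c/L$, the bound \eqref{ek} gives $\|V^{\od}\|_2^2\ge c/L$. The kernel
of $R$ is dominated by the corresponding kernel for the scalar function
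$L^{3/2}f(L(p-p_0))$, so $\|R\|_2\le C/L$ by scaling. Therefore
\begin{equation}\label{Wod}
 c/L\le\|W^{\od}\|_2^2\le C .
\end{equation}

For $0\le t\le1$, let $A=t(W^{-+}-W^{+-})$ and
$Q_t=e^A(\Pi_-+\gamma)e^{-A}-\Pi_-$. This is a pure state, and its charge is
$\pm1$ by continuity in $t$. We have
$$
 Q_t=\gamma-tW^{\od}+[A,\gamma]+Y_t,\qquad \|Y_t\|_1\le C\|A\|_2^2 .
$$
The derivative of $\E^0$ at $\gamma$ in an off-diagonal direction $Y$ equals
$\Tr(W^{\od}Y)$. It vanishes for $Y=[A,\gamma]$, because $W\varphi=0$. Thus
$$
 \E^0(Q_t)\le m+o(L^{-1})-(t-Ct^2)\|W^{\od}\|_2^2 .
$$
We fix $t>0$ small and then take $L$ large. The claim follows from
\eqref{Wod}.
\end{proof}

\section{Properties of ground states}\label{s4}

Throughout this section, $Q=P-\Pi_-$ is a ground state for $E^\nu(N)$, where
$N\in\Z$. The case $\nu=0$ is included.

\subsection{The self-consistent equation}

\begin{lemma}\label{lem:EL}
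We have $[H,P]=0$. Moreover, $H\le\mu$ on $\ran P$, and $H\ge-\mu$ on $\ker P$.
\end{lemma}

\begin{proof}
Conjugation of $P$ by $e^{tA}$, with $A=-A^*$ of finite rank, preserves the
charge. By \eqref{expand}, $\Tr(H[A,P])=0$ for all such $A$, so $[H,P]=0$.

Let $\varphi\in\ran P$ be normalized. Subadditivity (Lemma~\ref{lem:lieb}) and
\eqref{expand} give
$$
 E^\nu(N)-E^0(1)\le E^\nu(N-1)\le\E^\nu(Q-\pr\varphi)
 =E^\nu(N)-\langle\varphi,H\varphi\rangle .
$$
Hence $\langle\varphi,H\varphi\rangle\le\mu$. For $\varphi\in\ker P$, we use
$Q+\pr\varphi$ and $E^0(-1)$ in the same way.
\end{proof}

\subsection{Momentum distribution}
For a Hilbert--Schmidt operator $Y$, let
$$
 a_Y(p)=\Big(\int|Y(p,p')|^2\d p'\Big)^{1/2},
$$
extended by zero outside $B_\Lambda$. Then $a_Y\in L^2$, and
$a_{YB}\le\|B\|a_Y$ for bounded $B$.

\begin{lemma}\label{lem:L4}
The functions $a_Q$ and $a_R$ belong to $L^4$.
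\end{lemma}

\begin{proof}
Let $Y=\Pi_+Q=\Pi_+P$. Since $[H,P]=0$,
$$
 \omega Y-YH=-\Pi_+WP=-W^{+-}-\Pi_+WQ .
$$
We read this equation row by row. As $Y=YP$, the adjoint of each row of
$Y(p,\cdot)$ lies in $\ran P$. On this subspace, $\omega(p)-H\ge m-\mu$, which is
positive by Theorem~\ref{thm:self}. Hence
$$
 a_Y\le(m-\mu)^{-1}(a_{W^{\od}}+a_{WQ}).
$$
The operator $Y'=-\Pi_-Q=\Pi_-(1-P)$ satisfies
$\omega Y'+Y'H=W^{-+}-\Pi_-WQ$, and $\omega(p)+H\ge m-\mu$ on $\ker P$. So the
same bound holds for $a_{Y'}$.

By Minkowski's inequality, $a_{VQ}\le|v|*a_Q$ and $a_R\le\cK a_Q$. We obtain
\begin{equation}\label{boot}
 a_Q\le C(a_{V^{\od}}+h*a_Q),\qquad
 h(k)=|v(k)|+|k|^{-2}\chi(|k|\le2\Lambda).
\end{equation}
By \eqref{ek} and Minkowski's inequality,
$$
 \|a_{V^{\od}}\|_{L^4}^2\le\int|v(k)|^2\|e_k\|_{L^4}^2\,\d k<\infty .
$$
Since $|k|v\in L^2$ and $|k|^{-1}\in L^{8/3}_{\rm loc}$, we have
$h\in L^{8/7}$. Convolution with $h$ maps $L^2$ to $L^{8/3}$, and $L^{8/3}$ to
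$L^4$. Two applications of \eqref{boot} give $a_Q\in L^4$. Then $a_R\in L^4$ as
well.
\end{proof}

\subsection{Infrared behaviour}
Let $f$ be a function on $\{|k|\le2\Lambda\}$, either scalar or with values
$f(k)\in L^2(\Omega_k,\C^{4\times4})$. We call $f$ \emph{negligible} if
$$
 \int e^{-L^2|k|^2}\|f(k)\|^2\,\d k=o(L^{-1})\qquad(L\to\infty).
$$
For $f=|k|^{-1}$ this integral is of exact order $L^{-1}$. The function
$g(k)/|k|$ is negligible if $g$ is bounded and tends to zero at the origin.
Every $f$ with $\|f(\cdot)\|\in L^3$ is negligible too. Indeed, a bounded part
of $f$ contributes $O(L^{-3})$. By H\"older's inequality, a remainder of
$L^3$-norm $\delta$ contributes at most $C\delta^2L^{-1}$.

\begin{lemma}\label{lem:negl}
The fibres of $Q^{\dg}$, $RQ$, $QR$, $VQ$, $QV$ and $VSQ$ are negligible.
\end{lemma}

\begin{proof}
By \eqref{T}, $Q^{\dg}=SQ^2$. The Schwarz inequality gives
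$$
 |Q^2(p+k,p)|\le a_Q(p+k)a_Q(p),\qquad |(RQ)(p+k,p)|\le a_R(p+k)a_Q(p).
$$
By Lemma~\ref{lem:L4}, the fibres of $Q^{\dg}$ and $RQ$ are bounded in norm,
uniformly in $k$.

The norms of the fibres of $VQ$ and $VSQ$ are at most $|v|*g$, where
$g(k)=\|Q[k]\|$. The inverse Fourier transform of $|v|$ lies in $L^6$ by
Sobolev's inequality, and that of $g$ lies in $L^2$. Their product is in
$L^{3/2}$, so $|v|*g\in L^3$ by the Hausdorff--Young inequality. The remaining
cases follow from $\|Y^*[k]\|=\|Y[-k]\|$.
\end{proof}

We now introduce the linear response of the vacuum. On
$L^2(\Omega_k,\C^{4\times4})$, let
$$
 \cM_k=\omega(p+k)+\omega(p)-\alpha\cK ,
$$
and let $\cL_k$ be its compression to $\cO_k$. Kato's inequality holds with
$|p+k|$ as well as with $|p|$. Averaging the two versions, we find
$2\kappa m\le\cM_k\le C$, and the same bounds hold for $\cL_k$. We define the
dielectric function
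\begin{equation}\label{eps}
 \varepsilon(k)=1+\frac{\alpha}{2\pi^2|k|^2}\langle e_k,\cL_k^{-1}e_k\rangle .
\end{equation}

\begin{lemma}\label{lem:eps}
We have $1\le\varepsilon(k)\le C$. The limit
$\varepsilon_0=\lim_{k\to0}\varepsilon(k)$ exists, and $\varepsilon_0>1$.
\end{lemma}

\begin{proof}
By \eqref{ek}, only the existence of the limit requires proof. By the rotation
covariance of \eqref{free2}, $\varepsilon(k)$ depends only on $|k|$. Let
$k=s\theta$ with a fixed unit vector $\theta$, and let $s\downarrow0$. We regard
all $\cO_k$ as subspaces of $L^2(B_\Lambda,\C^{4\times4})$, and extend $\cL_k$ by
the identity on $\cO_k^\perp$. Since $\cD$ is continuous, these operators
converge strongly. They are uniformly positive, so their inverses converge
strongly too. Finally, $\Pi_-\in W^{1,2}(B_\Lambda)$ implies that
$e_k/s\to(\theta\cdot\nabla\Pi_-)S$ in $L^2$.
\end{proof}

The next theorem isolates the part of the cloud that matters at order
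$L^{-1}$.

\begin{theorem}\label{thm:IR}
Let $z=N-Z$. Up to negligible functions,
\begin{equation}\label{IR}
 \frac{r(k)}{|k|}=\frac{z}{\varepsilon(k)|k|},\qquad
 Q[k]=-\frac{\alpha z}{2\pi^2\varepsilon(k)|k|^2}\,\cL_k^{-1}e_k .
\end{equation}
\end{theorem}

\begin{proof}
The off-diagonal blocks of $[\cD+W,\Pi_-+Q]=0$ are
\begin{align*}
 \omega Q^{+-}+Q^{+-}\omega+W^{+-}&=-[W,Q]^{+-},\\
 \omega Q^{-+}+Q^{-+}\omega+W^{-+}&=[W,Q]^{-+}.
\end{align*}
We pass to the fibres and use $R[k]=\cK Q^{\od}[k]+\cK Q^{\dg}[k]$. By
Lemma~\ref{lem:negl},
\begin{equation}\label{lin}
 Q^{\od}[k]=-\alpha v(k)\cL_k^{-1}e_k+y(k),
\end{equation}
where $y$ is negligible. The function $n=\hat\rho_{Q^{\dg}}-\hat\nu$ is bounded
and continuous, because $Q^{\dg}$ is of trace class and $\nu\in L^1$. Moreover,
$n(0)=z$. Inserting \eqref{lin} into
$r(k)=n(k)+\langle e_k,Q^{\od}[k]\rangle$, we obtain
$$
 \varepsilon(k)r(k)=z+\big(n(k)-n(0)\big)+\langle e_k,y(k)\rangle .
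$$
After division by $|k|$, the last two terms are negligible, by \eqref{ek}. This
proves the first formula. The second follows from the first, together with
\eqref{lin}, \eqref{ek} and the negligibility of $Q^{\dg}[k]$.
\end{proof}

\section{Approximate ground state for two distant clusters}\label{s5}

Let $M,K\in\Z$, and suppose that $Q_1$ and $Q_2$ are ground states for
$E^\nu(M)$ and $E^0(K)$. We attach the indices $1$ and $2$ to the associated
objects, and put $z_1=M-Z$, $z_2=K$. A superscript $b$ denotes translation by
$b\in\R^3$, so that $Y^b[k]=e^{-ikb}Y[k]$. We average over $b$ with a Gaussian
weight:
$$
 \Av f=(4\pi L^2)^{-3/2}\int f(b)\,e^{-|b|^2/4L^2}\d b,\qquad
 \Av e^{-ikb}=e^{-L^2|k|^2}.
$$

\subsection{Overlap estimates}
The overlap of the two clusters is measured by
$$
 \Delta_b=Q_1Q_2^b+Q_2^bQ_1 .
$$

\begin{lemma}\label{lem:overlap}
The norm $\|\Delta_b\|_1$ is bounded and tends to zero as $|b|\to\infty$.
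Furthermore, $\Av\|\Delta_b\|_2^2\le CL^{-3}$.
\end{lemma}

\begin{proof}
The first statement is clear for operators of finite rank. It extends by the
inequality $\|YY'\|_1\le\|Y\|_2\|Y'\|_2$. For the second statement, we write
$$
 (Q_1Q_2^b)(p,p')=e^{ip'b}\int Q_1(p,l)Q_2(l,p')e^{-ilb}\,\d l .
$$
Plancherel's theorem and Lemma~\ref{lem:L4} give
$$
 \int\|Q_1Q_2^b\|_2^2\,\d b
 \le(2\pi)^3\int a_{Q_1}(l)^2a_{Q_2}(l)^2\,\d l<\infty .
$$
The Gaussian weight is at most $CL^{-3}$.
\end{proof}

\subsection{The trial state}
In general $Q_1+Q_2^b$ violates the Pauli principle. We correct it by passing
to the nearest projection. To first order, this is McWeeny's purification of
a density matrix \cite{Mc}.

\begin{lemma}\label{lem:trial}
There is $b_0$ such that for $|b|\ge b_0$,
$$
 E^\nu(M+K)\le E^\nu(M)+E^0(K)+I_1(b)+I_2(b)+I_3(b),
$$
where the $I_j$ are the bounded functions on $\R^3$ given by
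\begin{align*}
 I_1(b)&=\alpha D(\rho_{Q_1}-\nu,\rho_{Q_2^b})-\alpha X(Q_1,Q_2^b)
 +\Tr(\omega\Delta_b),\\
 I_2(b)&=\alpha\,{\rm Re}\Tr\big((V_1+V_2^b)S\Delta_b\big),\\
 I_3(b)&=C\big(\|\Delta_b\|_2+\|\Delta_b\|_1^{4/3}\|\Delta_b\|_2^{2/3}\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $F=\Pi_-+Q_1+Q_2^b$. Both states are pure, so $F^2-F=\Delta_b$. For large
$|b|$, the spectrum of $F$ therefore lies in the set $|t^2-t|\le1/8$. On this
set,
$$
 \chi(t>1/2)=t+(1-2t)(t^2-t)+O\big((t^2-t)^2\big).
$$
Hence the projection $\chi(F>1/2)$ equals $F+G$, where
\begin{equation}\label{G}
 \|G-(1-2F)\Delta_b\|_1\le C\|\Delta_b\|_2^2,\qquad
 \|G\|_j\le C\|\Delta_b\|_j\quad(j=1,2).
\end{equation}
Our trial state is $\Gamma=Q_1+Q_2^b+G$. It is pure, so its charge $M+K+\Tr G$
is an integer. Since $\|G\|_1\to0$, the charge equals $M+K$ for large $|b|$.

We apply \eqref{expand} at $Q_1+Q_2^b$ and drop the term $-X(G,G)\le0$. This
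gives
\begin{align*}
 \E^\nu(\Gamma)\le{}&E^\nu(M)+E^0(K)
 +\alpha D(\rho_{Q_1}-\nu,\rho_{Q_2^b})-\alpha X(Q_1,Q_2^b)\\
 &+\Tr\big((\cD+W_1+W_2^b)G\big)+\frac\alpha2D(\rho_G,\rho_G).
\end{align*}
In the trace we use \eqref{G} and $1-2F=S-2Q_1-2Q_2^b$. Every term in which
$\Delta_b$ is multiplied by one of the Hilbert--Schmidt operators $Q_1$,
$Q_2^b$, $R_1$, $R_2^b$ is $O(\|\Delta_b\|_2)$. Since $\cD S=\omega$, the trace
equals
$$
 \Tr(\omega\Delta_b)+I_2(b)+O(\|\Delta_b\|_2).
$$
Finally, $\|\hat\rho_G\|_{L^\infty}\le\|G\|_1$ and
$\|\hat\rho_G\|_{L^2}\le C\|G\|_2$. Splitting the Coulomb integral at $|k|=s$,
we get
$$
 D(\rho_G,\rho_G)\le C\inf_{s>0}\big(s\|G\|_1^2+s^{-2}\|G\|_2^2\big)
 \le C\|G\|_1^{4/3}\|G\|_2^{2/3}.
$$
Together with \eqref{G}, this proves the lemma.
\end{proof}

\subsection{The interaction energy}

\begin{theorem}\label{thm:int}
As $L\to\infty$,
\begin{equation}\label{int}
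 \Av(I_1+I_2+I_3)=\frac{\alpha z_1z_2}{\sqrt\pi\,\varepsilon_0L}+o(L^{-1}).
\end{equation}
Consequently, \eqref{strict} holds if $(M-Z)K<0$ and both $E^\nu(M)$ and
$E^0(K)$ have ground states.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:overlap} and H\"older's inequality,
$$
 \Av I_3\le CL^{-3/2}+C\big(\Av\|\Delta_b\|_1^2\big)^{2/3}L^{-1}=o(L^{-1}).
$$

The right sides of \eqref{IR} are bounded in norm by $C/|k|$. Hence
\begin{equation}\label{size}
 \int_{|k|\le2\Lambda}e^{-L^2|k|^2}
 \Big(\|Q_j[k]\|^2+\frac{|r_j(k)|^2}{|k|^2}\Big)\d k\le\frac CL .
\end{equation}
Let $Y_j=V_jSQ_j+Q_jV_jS$. By cyclicity of the trace,
$$
 I_2(b)=\alpha\,{\rm Re}\big(\Tr(Y_1Q_2^b)+\Tr(Q_1Y_2^b)\big).
$$
For any Hilbert--Schmidt operators $Y$ and $Y'$,
$$
 \big|\Av\Tr(YY'^{\,b})\big|
 \le\int e^{-L^2|k|^2}\|Y[-k]\|\,\|Y'[k]\|\,\d k .
$$
The fibres of $Y_j$ are negligible by Lemma~\ref{lem:negl}. Thus \eqref{size}
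and the Schwarz inequality give $\Av I_2=o(L^{-1})$.

For the main term we have the identity
$$
 \Av I_1=\int_{|k|\le2\Lambda}e^{-L^2|k|^2}
 \Big(\frac{\alpha\,\overline{r_1(k)}\,r_2(k)}{2\pi^2|k|^2}
 +\langle Q_1[k],\cM_kQ_2[k]\rangle\Big)\d k .
$$
We substitute \eqref{IR}. By \eqref{size} and the Schwarz inequality, the error
is $o(L^{-1})$. By \eqref{eps}, the expression in parentheses becomes
$$
 \frac{\alpha z_1z_2}{2\pi^2|k|^2\varepsilon(k)^2}
 +\frac{\alpha z_1z_2\,(\varepsilon(k)-1)}{2\pi^2|k|^2\varepsilon(k)^2}
 =\frac{\alpha z_1z_2}{2\pi^2|k|^2\varepsilon(k)} .
$$
Now \eqref{int} follows from Lemma~\ref{lem:eps} and
$\int_{\R^3}e^{-L^2|k|^2}|k|^{-2}\d k=2\pi^{3/2}/L$.

The ball $|b|<b_0$ contributes only $O(L^{-3})$ to the average. If $z_1z_2<0$,
there is therefore a point $b$ with $|b|\ge b_0$ at which $I_1+I_2+I_3<0$.
Lemma~\ref{lem:trial} then yields \eqref{strict}.
\end{proof}

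\section{Proof of Theorems \ref{main}--\ref{main3}}\label{s6}

\subsection{Proof of Theorem~\ref{main}}
Consider an identity
\begin{equation}\label{dec}
 E^\nu\Big(N_0+\sum_jK_j\Big)=E^\nu(N_0)+\sum_jE^0(K_j)
\end{equation}
with $N_0\in\Z$ and finitely many integers $K_j\neq0$, in which all energies
on the right have ground states. Subadditivity forces
\begin{align*}
 E^\nu(N_0+K_j)&=E^\nu(N_0)+E^0(K_j),\\
 E^0(K_i+K_j)&=E^0(K_i)+E^0(K_j)\qquad(i\neq j).
\end{align*}
Theorem~\ref{thm:int}, applied with the given $\nu$ and with $\nu=0$, shows that
\begin{equation}\label{signs}
 (N_0-Z)K_j\ge0,\qquad K_iK_j>0\qquad\text{for all }i,j .
\end{equation}

Suppose now that $(M-Z)K<0$ and that \eqref{strict} fails. By subadditivity,
the two sides of \eqref{strict} are equal. We decompose $E^\nu(M)$ and $E^0(K)$
according to Lemma~\ref{lem:dec}, and obtain an identity of the form
\eqref{dec}. Some of the $K_j$ add up to $K$, and the others add up to $M-N_0$.
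By \eqref{signs}, every $K_j$ has the sign of $K$, and $(N_0-Z)K\ge0$. Hence
$$
 (M-Z)K=(M-N_0)K+(N_0-Z)K\ge0,
$$
which is a contradiction. \qed

\subsection{Proof of Theorem~\ref{main2}}
By Lemma~\ref{lem:dec} i), $E^\nu(N)$ has a ground state if \eqref{binding} holds
for all $K\in\Z\setminus\{0\}$. If $|N-Z|<1$, then $(N-K-Z)K<0$ for all these
$K$, and Theorem~\ref{main} gives i).

For ii), we write $E^0(\pm1)=\sum_jE^0(K_j)$ as in Lemma~\ref{lem:dec} ii). By
\eqref{signs}, the $K_j$ have a common sign. Their sum is $\pm1$, so there is
only one of them.

If $N\le Z-1$, the only binding conditions not covered by Theorem~\ref{main}
are those in \eqref{positron}. It remains to prove the last assertion of iii).
Its hypothesis implies $N\ge1$. Let $Q\in\cQ$ have charge $N+j$. For $0<t\le1$
we have $tQ\in\cQ$, and
\begin{align*}
 \frac{\d}{\d t}\E^\nu(tQ)
 &=\Tr(\omega T)-\alpha tX(Q,Q)+\alpha D(t\rho_Q-\nu,\rho_Q)\\
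 &\ge\Big(1-\frac{\pi\alpha}2\Big)(N+j)-\frac{\alpha D(\nu,\nu)}{4t}.
\end{align*}
We integrate over $N/(N+j)\le t\le1$, use $\log(1+j/N)\le j/N$, and take the
infimum over $Q$. Since $E^0(-j)\ge\kappa j$ by \eqref{coercive}, we obtain
$$
 E^\nu(N+j)+E^0(-j)-E^\nu(N)\ge
 j\Big(2-\frac{3\pi\alpha}4-\frac{\alpha D(\nu,\nu)}{4N}\Big)>0 .
$$
This is \eqref{positron}. \qed

\subsection{Proof of Theorem~\ref{main3}}
The integral in the theorem equals
$\pi^{-3/2}L^3\int r(k)e^{-L^2|k|^2}\d k$. The region $|k|>2\Lambda$ gives an
exponentially small contribution. In the remaining region,
Theorem~\ref{thm:IR} gives $r(k)=(N-Z)/\varepsilon(k)+|k|f(k)$ with a negligible
$f$. By the Schwarz inequality, the second term contributes at most
$CL^3L^{-5/2}\,o(L^{-1/2})=o(1)$. By Lemma~\ref{lem:eps}, the contribution of
the first term tends to $(N-Z)/\varepsilon_0$. \qed

\section{Appendix}

\begin{lemma}\label{lem:vac}
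The functions $\cD$ and $\Pi_\pm$ belong to $W^{1,s}(B_\Lambda)$ for all
$s<\infty$, and they are $C^1$ in the interior of $B_\Lambda$. The function
$\omega$ attains its minimum at an interior point. The bounds \eqref{ek} hold.
\end{lemma}

\begin{proof}
The integral term in \eqref{free} is $\frac\alpha2\cK S$, with $S$ extended by
zero. The components of $\nabla\cK$ are Riesz transforms, which are bounded on
$L^s(\R^3)$ for $1<s<\infty$. So $\cD\in W^{1,s}(B_\Lambda)$. Since $\omega\ge1$,
the same holds for $S=\cD/\omega$. Let $\zeta$ be a smooth cutoff function
supported in the interior of $B_\Lambda$. Then
$\cK(\zeta S)\in W^{2,s}_{\rm loc}$, and $\cK((1-\zeta)S)$ is smooth on any open
set where $\zeta=1$. This proves the $C^1$ property.

By \eqref{free}, $\omega(0)\le1+\alpha\Lambda/\pi<1+4\Lambda/\pi^2$. For
$\Lambda\ge1$ this is less than $\sqrt{1+\Lambda^2}$, which is a lower bound for
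$\omega$ on the boundary of $B_\Lambda$.

The upper bounds in \eqref{ek} follow from $\Pi_-\in W^{1,4}(B_\Lambda)$. By
\eqref{free2} and continuity, $S(0)=\beta$, while $S(p)\neq\beta$ for $p\neq0$.
Thus, for every unit vector $\theta$, the continuous function
$\theta\cdot\nabla\Pi_-$ does not vanish identically on $B_{\Lambda/2}$. By
compactness, its norm in $L^2(B_{\Lambda/2})$ is bounded below uniformly in
$\theta$. This gives the lower bound.
\end{proof}

The next lemma is due to \cite{HLS2}, and it rests on Lieb's variational
principle \cite{Li}. Lemma~\ref{lem:dec} is a variant of the compactness theorem
of \cite{HLS2}. We give proofs of the forms that we use. Below, $J$ denotes an
orthogonal projection of finite rank that commutes with $\Pi_-$, and
$J^\perp=1-J$. If $Q\in\cQ$, then $JQJ$ and $J^\perp QJ^\perp$ belong to $\cQ$.
As $J\uparrow1$, they converge in $\cX$ to $Q$ and to $0$, respectively.

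\begin{lemma}\label{lem:lieb}
\begin{itemize}
\item[i)] Every ground state has the form $Q_0+\delta\pr\varphi$, where $Q_0$
is pure, $\varphi\in\ker(\Pi_-+Q_0)$ is normalized, and $0\le\delta<1$.
\item[ii)] The function $E^\nu$ is concave on $[K,K+1]$ for every $K\in\Z$.
\item[iii)] For all $s,s'\in\R$, $E^\nu(s+s')\le E^\nu(s)+E^0(s')$. Moreover,
$E^\nu$ is continuous.
\end{itemize}
\end{lemma}

\begin{proof}
i) Since $Q$ is compact, the spectrum of $\Pi_-+Q$ in $(0,1)$ consists of
eigenvalues. Suppose that $\varphi,\psi$ are orthonormal eigenvectors with
eigenvalues in $(0,1)$, and let $Y=\pr\varphi-\pr\psi$. For small $|t|$, $Q+tY$
is a state of the same charge. Its energy is strictly concave in $t$, because
$$
 D(\rho_Y,\rho_Y)-X(Y,Y)=-\iint
 \frac{|\varphi(x)\otimes\psi(y)-\psi(x)\otimes\varphi(y)|^2}{|x-y|}\,\d x\,\d y<0 .
$$
This contradicts minimality.

ii) The infimum $E^\nu(s)$ may be taken over states with $Q=JQJ$ for some $J$.
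Indeed, the small change of charge caused by $Q\mapsto JQJ$ is repaired by a
convex combination with a fixed state of this type that has larger or smaller
charge. For fixed $J$ and fixed charge a minimizer exists, and the argument of
i) applies to it. Hence, for $0\le\delta\le1$, $E^\nu(K+\delta)$ is the infimum
of $\E^\nu(Q_0+\delta\pr\varphi)$ over pairs $(Q_0,\varphi)$ as in i) with
$q(Q_0)=K$. By \eqref{expand}, these functions of $\delta$ are affine.

iii) Let $Q_j=J_jQ_jJ_j$, $j=1,2$, be states with charges $s$ and $s'$. As
$|b|\to\infty$, the ranges of $J_1$ and $J_2^b$ become orthogonal.
Orthogonalizing separately in $\ran\Pi_+$ and $\ran\Pi_-$, we obtain a state of
charge $s+s'$ that differs from $Q_1+Q_2^b$ by $o(1)$ in trace norm. Its energy
tends to $\E^\nu(Q_1)+\E^0(Q_2)$ by the Riemann--Lebesgue lemma. This proves
subadditivity. States of rank one give $E^0(s')\le C|s'|$ for $|s'|\le1$, and
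continuity follows.
\end{proof}

\begin{lemma}\label{lem:dec}
\begin{itemize}
\item[i)] For $N\in\Z$ there is $N_0\in\Z$ such that $E^\nu(N_0)$ has a ground
state and $E^\nu(N)=E^\nu(N_0)+E^0(N-N_0)$.
\item[ii)] For $K\in\Z\setminus\{0\}$ there are finitely many integers
$K_j\neq0$ with sum $K$ such that each $E^0(K_j)$ has a ground state and
$E^0(K)=\sum_jE^0(K_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $Q_n$ be a minimizing sequence for $E^\nu(N)$. After passing to a
subsequence, $Q_n\rightharpoonup Q$ weakly in the Hilbert--Schmidt class. By
Fatou's lemma, $Q\in\cQ$. Consider the continuous seminorm
$$
 \|Y\|_*=|\Tr Y^{\dg}|+|\Tr\cD Y^{\dg}|+D(\rho_Y,\rho_Y)^{1/2}+X(Y,Y)^{1/2}
$$
on $\cX$. For fixed $J$, the operator $(Q_n-Q)-J^\perp(Q_n-Q)J^\perp$ is a finite
sum of terms $|\varphi\rangle\langle\psi_n|$ and their adjoints, where $\varphi$
is fixed and $\psi_n\rightharpoonup0$. Because of the momentum cutoff, the
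$\psi_n(x)$ are uniformly bounded and tend to zero locally uniformly. Hence the
seminorm of this sum tends to zero.

If $J_n\uparrow1$ slowly enough, the states $Q_n'=J_n^\perp Q_nJ_n^\perp$
therefore satisfy $\|Q_n-Q-Q_n'\|_*\to0$. The cross terms $X(Q,Q_n-Q)$ and
$D(\rho_Q-\nu,\rho_{Q_n-Q})$ tend to zero by weak convergence. With $s=q(Q)$, we
conclude that
$$
 \E^\nu(Q_n)=\E^\nu(Q)+\E^0(Q_n')+o(1),\qquad q(Q_n')\to N-s .
$$
By Lemma~\ref{lem:lieb} iii), $Q$ is a ground state for $E^\nu(s)$, and
$$
 E^\nu(N)=\E^\nu(Q)+E^0(N-s).
$$
If $s\in\Z$, we are done. Otherwise, write $Q=Q_0+\delta\pr\varphi$ with
$0<\delta<1$. The function
$$
 t\mapsto\E^\nu(Q_0+t\pr\varphi)+E^0\big(N-q(Q_0)-t\big)
$$
is concave on $[0,1]$. It is at least $E^\nu(N)$, with equality at the interior
point $\delta$. Hence it is constant, and either of the two integers adjacent to
$s$ can serve as $N_0$.

ii) We claim that for $\nu=0$ and $N=K\neq0$, one can achieve $N_0\neq0$ in i).
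Let $T_n=Q_n^{++}-Q_n^{--}$ and $\tau_n(x)=\tr T_n(x,x)$. The functions $\tau_n$
are bounded in $L^1$. Suppose that $\|\tau_n\|_{L^\infty}\to0$. Since
$|Q_n^{\dg}(x,y)|^2\le C\tau_n(x)\tau_n(y)$, we then have
$X(Q_n^{\dg},Q_n^{\dg})\to0$. Put $B_n=Q_n^{\od}$. The diagonal blocks of
\eqref{T} show that $T_n\ge B_n^2$. Also, $\Tr S(T_n-B_n^2)=K$, because
$\Tr SB_n^2=0$. Kato's inequality now gives
$$
 \E^0(Q_n)\ge\Tr\omega(T_n-B_n^2)+o(1)\ge m|K|+o(1).
$$
This is impossible, since $E^0(K)\le\mu|K|<m|K|$ by subadditivity and
Theorem~\ref{thm:self}.

After a translation and passage to a subsequence, we may thus assume
$\tau_n(0)\ge c$. Evaluation at a point is a bounded functional on $\h$, so the
weak limit $Q$ is not zero. By \eqref{coercive}, the only ground state for
$E^0(0)=0$ is zero. Hence $s\neq0$, and we can choose $N_0\neq0$, as claimed.

We set $K_1=N_0$ and repeat the argument with $K-K_1$, unless this is zero. By
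\eqref{coercive}, each step lowers the remaining energy by at least $\kappa m$.
The procedure therefore stops after finitely many steps.
\end{proof}

\end{document}
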